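\documentclass[11pt]{report}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{THM}{Theorem}
\newtheorem{COR}{Corollary}
\newtheorem{thm}{Theorem}[chapter]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{question}{Question}

\DeclareMathOperator{\aut}{Aut}
\DeclareMathOperator{\out}{Out}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cP}{\mathcal P}
\newcommand{\bs}{\mathbf s}

\title{Conjugacy and Centralizers for\\
Outer Automorphisms of Hyperbolic Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We solve the conjugacy problem in $\out(\Gamma)$ and $\aut(\Gamma)$
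for every virtually torsion-free word hyperbolic group $\Gamma$,
by a single algorithm that takes a presentation of $\Gamma$ as input.
We also prove that centralizers of elements in these groups are finitely
generated, compute generators for them, and solve the Whitehead problem
for their action on $\Gamma$.
As applications, the conjugacy problem is solvable in every mapping torus
$\Gamma\rtimes\Z$, and fixed subgroups of automorphisms of $\Gamma$ are
computable. The proof is an induction along a hierarchy of train track maps
on graphs of groups.
\end{abstract}

\chapter*{Introduction}

One test of a structure theory for automorphisms is whether it can tell
two of them apart. For mapping classes of surfaces, the conjugacy problem
was solved by Hemion \cite{Hem79}. For free groups, the role of Thurston's
normal form is taken by the train track maps of Bestvina and Handel
\cite{BH92}. Lyman \cite{Lym20,Lym22} constructed train track maps on graphs
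of groups and used them to sort the outer automorphisms of any hyperbolic
group into three dynamical types. Here we use these maps to classify outer
automorphisms up to conjugacy and to find their centralizers.

\begin{THM}\label{T1}
There is an algorithm that, given a finite presentation of a virtually
torsion-free hyperbolic group $\Gamma$ and two automorphisms of $\Gamma$,
decides whether they are conjugate in $\out(\Gamma)$.
The centralizer of each element of $\out(\Gamma)$ is finitely generated,
and the algorithm computes a generating set.
The same statements hold for $\aut(\Gamma)$.
\end{THM}

There is no restriction on the number of ends of $\Gamma$ or on the growth of
the automorphisms. The theorem covers all torsion-free hyperbolic groups, all
residually finite ones, and in particular all virtually free groups, such as
the free products $W_n$ of groups of order two that motivate \cite{Lym20}.
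The conjugator can also be asked to respect conjugacy classes.

\begin{THM}\label{T2}
Given in addition finite tuples $\mathbf u_1,\dots,\mathbf u_m$ and
$\mathbf u'_1,\dots,\mathbf u'_m$ in $\Gamma$, one can decide whether some
element of $\out(\Gamma)$ conjugates the first automorphism to the second and
sends the conjugacy class of each $\mathbf u_i$ to that of $\mathbf u_i'$.
One can compute a finite generating set for the subgroup of the centralizer
that fixes the classes of the $\mathbf u_i$.
\end{THM}

\begin{COR}\label{C1}
For $\Gamma$ as above and $\Phi\in\aut(\Gamma)$, the conjugacy problem in
$\Gamma\rtimes_\Phi\Z$ and the $\Phi$-twisted conjugacy problem in $\Gamma$
are solvable, and generators for the fixed subgroup of $\Phi$ can be computed.
\end{COR}

Most earlier work concerns free groups; see \cite[Question 27]{BV06}, where an
approach announced by Lustig is also discussed. Conjugacy was decided for
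irreducible automorphisms by Sela \cite{Sel95} and Los \cite{Los96}, for linear
growth by Krsti\'c, Lustig and Vogtmann \cite{KLV01}, for atoroidal
automorphisms by Dahmani \cite{Dah16}, for unipotent polynomial growth by
Feighn and Handel \cite{FH19}, and in rank three in \cite{DFMT23}.
The work closest to ours is that of Dahmani and Touikan \cite{DT21,DT23},
continued by Bartlett \cite{Bar25}. They reduce conjugacy to several
problems, among them a mixed Whitehead problem, in the peripheral subgroups of
a relatively hyperbolic mapping torus. From Sela, Dahmani and Touikan we take
the idea of comparing mapping tori that carry marked elements, but we use none
of these results on conjugacy.

Finiteness properties of centralizers in $\out(F_n)$ are the subject of recent
work of Andrew, Guerch, Horbez and Wade \cite{AGHW26}. For the identity
automorphism, Theorem~\ref{T2} is due to Dahmani and Guirardel \cite{DG11}, and
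we rely on their theorem. Corollary~\ref{C1} is known for free groups
\cite{BMMV06,BM16}, and Martino \cite{Mar26} solved the conjugacy problem in
$\Gamma\rtimes\Z$ for $\Gamma$ torsion-free and one-ended.

\section*{Statement of Results}

All the statements above follow from Theorem~\ref{main}, which is designed to
be proved by induction.

\paragraph{Chapter \ref{ch1}: Suspensions and Systems.}
We look for isomorphisms between mapping tori that satisfy finitely many
equations with unknown integer exponents. The exponents appear because
different pieces of an automorphism can be iterated independently. We solve
such systems when the automorphism has finite order. In that case we also
describe which automorphisms of the vertex groups of a splitting extend to
solutions (Proposition~\ref{periodic}).

\paragraph{Chapter \ref{ch2}: Invariant Splittings.}
If the automorphism preserves a splitting over finite groups, its mapping torus
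acts on a canonical tree of cylinders. The cylinders are periodic, so they can
be eliminated, leaving a system on smaller groups (Proposition~\ref{split}).

\paragraph{Chapter \ref{ch3}: Train Track Maps.}
An expanding train track map determines subgroups on which every isomorphism of
mapping tori is known up to a computable finite ambiguity
(Proposition~\ref{pin}). If no splitting is preserved, these subgroups tie
together the peripheral subgroups of a relatively hyperbolic structure, and we
again obtain a system on smaller groups (Proposition~\ref{rigid}).

\paragraph{Chapter \ref{ch4}: Hyperbolic Groups.}
We treat one-ended groups by means of the JSJ decomposition and assemble the
induction.

\chapter{Suspensions and Systems}\label{ch1}

Two outer automorphisms are conjugate exactly when their mapping tori are
isomorphic over $\Z$. This chapter sets up a relative form of that isomorphism
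problem and solves its periodic case.

\section{Splittings and Suspensions}

In hyperbolic groups we use freely the algorithms for simultaneous conjugacy,
centralizers of tuples, finite subgroups and the number of ends (see
\cite{DG11}), and for presenting quasiconvex subgroups \cite{Kap96}. We also
use the following.

\begin{thm}[Dahmani--Guirardel {\cite[Sections 7 and 8]{DG11}}]\label{DG}
Given two hyperbolic groups, each with a finite list of tuples, one can decide
whether some isomorphism matches the tuples up to conjugacy. One can compute
generators for the group of automorphisms preserving each tuple up to
conjugacy, and a Stallings--Dunwoody decomposition relative to the subgroups
that the tuples generate.
\end{thm}

Let $\Gamma$ be hyperbolic and virtually torsion-free. A \emph{splitting} of
$\Gamma$ will always mean a minimal action without inversions on a tree with
\emph{finite} edge stabilizers. Its \emph{factor system} is its set of infinite
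vertex stabilizers. Factor systems are ordered by inclusion of subgroups, and
chains have bounded length by Grushko's theorem. For each family $\cK$ of
subgroups there is a least factor system $\cF(\cK)$ among splittings in which
all members of $\cK$ are elliptic.

The \emph{complexity} $\kappa(\Gamma)$ is the least Kurosh rank (number of
factors in the Grushko decomposition, cyclic ones included) of a torsion-free
subgroup of finite index. Vertex groups of nontrivial splittings have smaller
complexity.

An edge of a splitting divides $\partial\Gamma$ into two nonempty open and
closed sets. A \emph{line}, that is, a pair of distinct points of
$\partial\Gamma$, \emph{crosses} the edge if it meets both sets. Geodesics
representing such lines pass uniformly close to one point of the Cayley graph,
the \emph{position} of the edge. A line that crosses no edge lies in the
boundary of a unique vertex group.

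\begin{dfn}
A \emph{suspension} is a group $G$ with a nonzero homomorphism
$\chi\colon G\to\Z$ whose kernel $\Gamma$ is hyperbolic and virtually
torsion-free. An isomorphism of suspensions is \emph{admissible} if it
preserves $\chi$. We call $G$ \emph{periodic} if it has a central element $t$
with $\chi(t)\ne0$. An \emph{invariant splitting} is an action of $G$ on a tree,
without inversions, that restricts to a nontrivial splitting of $\Gamma$.
\end{dfn}

We write $G_v$ for a stabilizer and $\Gamma_v=G_v\cap\Gamma$. In an invariant
splitting the vertex stabilizers are suspensions and the edge stabilizers are
two-ended. Elements of infinite order are \emph{commensurable} if the cyclic
groups they generate meet nontrivially. Primes denote the data belonging to a
second suspension $G'$.

\section{Systems}

For a finite set $X$ of \emph{nodes}, let $G[X]$ be the groupoid with arrows
$(x,g,y)$, where $x,y\in X$ and $g\in G$, and product
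$(x,g,y)(y,h,z)=(x,gh,z)$. Isomorphisms of groupoids are always the identity on
nodes. So an isomorphism $\beta\colon G[X]\to G'[X]$ has the form
\[ \beta(x,g,y)=(x,\,z_x^{-1}\theta(g)z_y,\,y) \]
for an isomorphism $\theta\colon G\to G'$ and elements $z_x\in G'$. If $X$ is
empty, $\beta$ stands for $\theta$ modulo inner automorphisms.

\begin{dfn}
A \emph{system} consists of loops $g_x$, $g_x'$ of infinite order at each node
$x$; finitely many pairs of arrows $w_i\in G[X]$, $w_i'\in G'[X]$ with the same
ends; and a coset $L$ of a subgroup of some $\Z^m$. A \emph{solution} is an
isomorphism $\beta$ together with a \emph{vector} in $L$. Among the coordinates
of the vector are \emph{heights} $h_x$ and \emph{exponents} $a_i,b_i$, and we
require
\begin{equation}\label{eq}
\beta(g_x)=g_x',\qquad
\beta(w_i)=(g_x')^{a_i}\,w_i'\,(g_y')^{b_i},\qquad
\chi(\beta(w))=\chi(w)-h_x+h_y ,
\end{equation}
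where $w_i$ runs from $x$ to $y$, and $w$ is any arrow from $x$ to $y$.
\end{dfn}

The last equation makes $\theta$ admissible. An arrow is \emph{exact} if $L$
forces its exponents to vanish. The \emph{symmetries} of a system are the
solutions obtained on replacing the primed data by the unprimed data and $L$ by
$L-L$. They form a group, which acts simply transitively on the solutions if
there are any. To \emph{solve} a system is to decide whether it has a solution
and, if so, to find one together with a finite generating set for the
symmetries.

\begin{thm}\label{main}
There are algorithms, uniform over all suspensions, that do the following.
\begin{enumerate}
\item[(A)] Solve a given system.
\item[(B)] Decide whether $G$ has an invariant splitting in which finitely many
given elements are elliptic.
\item[(C)] Compute a \emph{root bound} for $G$: an integer $M\geq 1$ such that
$g^M=h^M$ whenever $g,h$ are commensurable and $\chi(g)=\chi(h)\ne0$.
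\end{enumerate}
\end{thm}

In (B) we may prescribe finitely generated subgroups, since such a subgroup is
elliptic once its generators and their pairwise products are. Part (A) for $G$
includes the conjugacy problem and the computation of centralizers for elements
of infinite order. Indeed, take $G'=G$ and two nodes, and make a generating set
of $G$ exact at the first node.

We use three ways of deriving one solvable problem from others.

\emph{Branching.} Suppose the solution set is a finite union of cosets of
subgroups of the symmetry group, and that we can solve for each piece. The
generators of these subgroups and the differences between chosen solutions then
generate all symmetries. A piece will often be the image of the solution set of
another system, with more nodes or more integer coordinates, under a map induced
by a homomorphism of symmetry groups.

\emph{Finite index conditions.} Suppose the symmetries act with finite orbits on
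objects whose equality is decidable. By computing an orbit and its Schreier
graph, we may require the solution to send one given object to another.

\emph{Polycyclic conditions.} Suppose the symmetries map to a
polycyclic-by-finite group, and that we know generators for the kernel. Then we
may require the image of the solution to lie in a given coset, because cosets of
subgroups can be intersected effectively \cite{BCRS91}.

For example, the kernel of the vector is the symmetry group of the same system
with $L=\{0\}$. So we may solve several systems subject to a joint condition
$L$. We regard this as one system on a disconnected groupoid.

\begin{lem}\label{exponents}
Let $G'$ act on a $\delta$-hyperbolic graph, with $\delta$ known and the action
and metric computable. Suppose loxodromic elements with a common endpoint are
commensurable. Let $\sigma,\tau$ be vertices. Suppose $g$ is loxodromic or fixes
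$\sigma$, and $h$ is loxodromic or fixes $\tau$. Then
$\{(a,b): d(\sigma,g^awh^b\tau)\le D\}$ is a computable finite union of cosets,
on each of which the exponents of loxodromic elements can be replaced by
constants without changing $g^awh^b$.
\end{lem}

\begin{proof}
The distance is $d(g^{-a}\sigma,wh^b\tau)$. Loxodromic orbits are
quasi-geodesics, and their constants can be found by the local-to-global
principle. If just one element is loxodromic, this bounds its exponent. If both
are, search in parallel for a relation $g^pwh^q=w$ with $pq\ne0$, and for points
beyond which the two orbits diverge in all directions. In the second case $a$
and $b$ are bounded. In the first, reduce $(a,b)$ modulo $(p,q)$ so that $a$ is
bounded; then so is $b$.
\end{proof}

\begin{lem}\label{roots}
Part (C) holds for periodic suspensions. It also holds for $G$ if the centralizer
of every element outside $\Gamma$ is virtually cyclic or conjugate into one of
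finitely many suspensions with known root bounds.
\end{lem}

\begin{proof}
Consider a virtually cyclic group whose finite subgroups have order at most $b$.
Elements $g,h$ of infinite order with $g^n=h^n$, $n\neq0$, differ by an element
of a finite normal subgroup, so their $(b!)^2$-th powers agree. Since $g$ and
$h$ centralize $g^n$, the second statement follows. In the periodic case,
$G/\langle t\rangle$ is hyperbolic, and we get $g^M=h^M$ in this quotient for a
computable $M$. Comparing values of $\chi$ gives equality in $G$.
\end{proof}

\begin{lem}\label{elementary}
Theorem~\ref{main} holds when $\Gamma$ is finite or two-ended.
\end{lem}

\begin{proof}
Here $G$ is virtually $\Z$ or $\Z^2$, and is periodic. As $\out(\Gamma)$ is
finite, we can decide whether there is an admissible isomorphism. The admissible
automorphisms of $G[X]$ form a computable polycyclic-by-finite group. Up to
finite index it is generated by changes of the $z_x$ and by multiplying a stable
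letter by central elements of $\Gamma$. Imposing \eqref{eq}, first for the $g_x$
and then for the $w_i$, amounts to intersecting cosets in polycyclic-by-finite
groups. This proves (A). An invariant splitting is an action on a line. It is
given by a homomorphism to $\Z$ from a normal subgroup $\Z^2$ of finite index,
invariant up to sign and nonzero on $\Gamma\cap\Z^2$. So (B) is linear algebra.
\end{proof}

\section{Extending Automorphisms of Vertex Groups}

Guirardel and Levitt \cite{GL15} showed that the automorphisms of a malnormal
quasiconvex subgroup that extend to the ambient hyperbolic group are, up to
finite index, those fixing finitely many tuples up to conjugacy. We need an
effective version for groupoids. We begin by extracting a statement from their
work.

\begin{lem}\label{GL}
Let $W$ be hyperbolic, let $\cP$ be a finite almost malnormal family of infinite
quasiconvex subgroups, and let $\cH$ be a finite family of finitely generated
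subgroups. Let $O\le\out(W)$ consist of the classes that preserve each
$P\in\cP$ up to conjugacy and act on each $H\in\cH$ as a conjugation. Then $W$
acts cocompactly on a tree $U$ with the following properties.
\begin{enumerate}
\item Each $H\in\cH$ is elliptic.
\item Each $P\in\cP$ is the stabilizer of a vertex $u_P$, and every edge is
incident to a translate of some $u_P$.
\item The stabilizer of each edge at $u_P$ has a finite generating tuple whose
$P$-conjugacy class has finite orbit under $O$.
\end{enumerate}
\end{lem}

\begin{proof}
Suppose first that $W$ is one-ended relative to $\cP\cup\cH$. By
\cite[Sections 3 and 4]{GL15}, the canonical elementary JSJ tree relative to
$\cP\cup\cH$ is $O$-invariant and has finitely generated edge groups. Each edge
joins a maximal elementary vertex to one that is quadratically hanging or rigid.
Edge groups at the former kind are two-ended, and a finite index subgroup of $O$
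acts on each rigid vertex group by conjugations. If $P$ is not a vertex
stabilizer, attach a new vertex $u_P$ by an edge with stabilizer $P$. Property 3
follows, the conjugating elements lying in $P$ by almost malnormality.

In general, apply this to the infinite vertex groups of a Stallings--Dunwoody
decomposition relative to $\cP\cup\cH$, whose conjugacy classes are permuted by
$O$, and refine. The additional edge groups are finite, and $P$ has finitely
many conjugacy classes of finite subgroups. Finally collapse the edges not
incident to a translate of any $u_P$.
\end{proof}

Let $V$ be a hyperbolic group acting cocompactly on a tree $Y$ with finite edge
stabilizers. Suppose that the nodes $x$ in a subset $X_0\subset X$ are placed at
vertices $\sigma_x$ of $Y$, and put
\[ \cE=\{(x,g,y)\in V[X] : x,y\in X_0,\ g\sigma_y=\sigma_x\}. \]
Let $\bar\chi\colon V[X]\to\Z/N$ be a homomorphism. Given primed data of the same
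kind, consider the problem of finding isomorphisms $\beta$ that carry $\cE$ to
$\cE'$ and $\bar\chi$ to $\bar\chi'$ and satisfy the first two equations of
\eqref{eq}, with no condition on the exponents. In this problem $g_x$ may have
finite order, and then there are no exponents at $x$. If $g_x$ has infinite
order, we assume that $x\notin X_0$ and that $g_x$ fixes no translate of any
$\sigma_y$.

A \emph{tag} is an arrow of $\cE$, or a tuple of loops of $\cE$ at one node taken
up to conjugation by loops of $\cE$ in the kernel of $\bar\chi$.

\begin{lem}\label{extend}
This problem can be solved. Let $\Sigma$ be its symmetry group. One can compute
generators for the subgroup of $\Sigma$ that is trivial on $\cE$ and has zero
exponents. One can also compute a finite list $\tau$ of tags, with finite
$\Sigma$-orbit, such that every automorphism of $\cE$ preserving $\bar\chi$ and
fixing $\tau$ extends to an element of $\Sigma$ with zero exponents.
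\end{lem}

\begin{proof}
\emph{Solving the problem.} First omit $\cE$, $\bar\chi$ and the exponents. The
$w_i$ and $g_x$ form a graph on $X$, and the loops in each of its components give
a tuple in $V$. A solution is an isomorphism matching these tuples up to
conjugacy, with a choice of conjugators. So Theorem~\ref{DG} and the computation
of centralizers solve the problem.

To take account of $\cE$, replace each of its components by the direct product
with a group $\langle c\rangle$ of order two. The enlarged group still splits
over finite groups with hyperbolic vertex groups, so it is hyperbolic. The arrows
between nodes of $X_0$ that commute with the loops $c$ are exactly those of
$\cE\times\langle c\rangle$. Thus solutions fixing these loops descend, on
killing them, to solutions preserving $\cE$, and all such solutions arise this
way. Preserving $\bar\chi$ is a finite index condition.

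To allow exponents, \emph{detach} the arrows: give each end of an arrow at a node
$x$ with $g_x$ of infinite order its own copy of $x$ and $g_x$. A solution of the
detached problem sends the arrow labeled $1$ between $x$ and a copy into the
centralizer of $g_x'$, which is virtually cyclic. That it lands in
$\langle g_x'\rangle$ is a finite index condition, and its value is then the
exponent.

The same method computes the subgroup in the statement, and the group of
automorphisms of $\cE$ preserving $\bar\chi$ and fixing given tags. So if a list
$\tau$ has the required properties, we can verify this by enumerating its orbit
and searching for extensions of finitely many generators. It remains to prove
that $\tau$ exists.

\emph{Choosing the tags.} Freely adjoin a loop $s_x$ of infinite order at each
$x\in X_0$, with $\bar\chi(s_x)=0$, and let symmetries fix these loops. Then $V$
becomes a hyperbolic group $W$, and the components of $\cE$ give a family $\cP$
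of infinite vertex groups in a decomposition of $W$ over finite groups. Let $K$
be the graph formed by the $w_i$, $g_x$ and $s_x$. Let $\cH$ consist of the
groups carried by the components of $K$ after detaching. Then $\Sigma$ maps to
the group $O$ of Lemma~\ref{GL}. Let $U$ be the tree given there.

A loop $g_x$ of infinite order lies in no conjugate of any $P$, so it fixes
exactly one vertex of $U$. This is also the fixed vertex of each detached
component containing a copy of $x$. Hence the group carried by each component of
$K$ itself is elliptic, and if it fixes a translate of some $u_P$, then it
belongs to $\cH$. List generating tuples for the groups of the latter kind,
conjugated into $P$, and for the edge groups at $u_P$. The $P$-conjugacy class of
each listed tuple has finite $\Sigma$-orbit.

If a listed tuple is conjugate into $\cE$, make it a tag. Otherwise use normal
forms $u_0s^{\pm1}u_1\cdots s^{\pm1}u_k$, with syllables $u_j\in\cE$. Fix a word
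in the tuple that is not conjugate into $\cE$. Consider the conjugates of the
tuple in which this word is cyclically reduced and begins with a letter
$s^{\pm1}$. They correspond to edges along an axis in a tree with trivial edge
stabilizers, so only finitely many distinct ones minimize the total number of
letters $s^{\pm1}$. Symmetries act syllable by syllable. So the syllables of a
minimizing conjugate have finite orbits, and we take them as tags.

\emph{Extending.} Let $\alpha$ preserve $\bar\chi$ and fix the tags. On each $P$
it induces an automorphism that conjugates each listed tuple by an element of
$\ker\bar\chi$. These automorphisms extend to an automorphism of $W$ that
preserves $\bar\chi$ and acts on every other vertex group of $U$ as conjugation
by an element of $\ker\bar\chi$. We can therefore choose elements
$z_x\in\ker\bar\chi$ so that the resulting automorphism of $W[X]$ fixes $K$. We
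can also choose elements $\tilde z_x$, for $x\in X_0$, so that it restricts to
$\alpha$ and fixes the $s_x$. Both choices fix $s_x$, so they differ by an
element of its centralizer $\langle s_x\rangle$. After the $s_x$ are killed they
agree, and we have the desired extension.
\end{proof}

\section{Periodic Suspensions}

Let $C$ and $C'$ be suspensions with central elements $t$ and $t'$, where
$\chi(t)=\chi(t')=N>0$. Consider a system on $C[X]$ whose image in
$V=C/\langle t\rangle$ is as in the last section, with $g_x=t$ for $x\in X_0$.
We write $\cE$ also for the preimage of $\cE$ in $C[X]$, and consider only
solutions sending $t$ to $t'$ and $\cE$ to $\cE'$.

\begin{prop}\label{periodic}
After branching, one can compute a system on $\cE$, with some extra nodes and
coordinates, whose solutions restrict to exactly the pairs
$(\beta|_\cE,\text{vector})$ coming from solutions on $C[X]$. One can compute
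generators for the symmetries that are trivial on $\cE$ and have zero vector.
In particular, (A) holds for periodic suspensions.
\end{prop}

\begin{proof}
Branch on the heights modulo $N$. At each node where $g_x$ has finite order in
$V$, branch on the exponents modulo that order. An arrow of $C[X]$ is determined
by its image in $V[X]$ and its value under $\chi$, and these are related only by
a congruence modulo $N$. So a solution consists of a solution to the problem of
Lemma~\ref{extend} and a vector in $L$ containing its exponents. The vector must
lie in the chosen residue classes and satisfy the linear equations obtained by
applying $\chi$ to \eqref{eq}.

Let $\Sigma_0$ be the stabilizer of $\tau$, and branch on the finitely many
cosets $\beta_j\Sigma_0$. By the extension property, the pairs
(restriction to $\cE$, exponents) coming from $\beta_j\Sigma_0$ form a
\emph{product}. One factor is a computable coset in a free abelian group. The
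other is the set of all isomorphisms that respect $\bar\chi$ and send $\tau$ to
$\beta_j(\tau)$.

The latter condition lifts to a system. An arrow $u$ of $\tau$ gives an equation
$\beta(u)=(t')^au'$. A tuple gives a new node carrying $t$, such equations for
loops at that node, and a congruence on its height. The statement about
symmetries is part of Lemma~\ref{extend}.

For the last assertion we may assume by Lemma~\ref{elementary} that the kernel is
nonelementary. Then only finitely many central elements $t'$ have $\chi(t')=N$.
Branch on them and take $X_0$ empty.
\end{proof}

\chapter{Invariant Splittings}\label{ch2}

A suspension may have infinitely many invariant splittings. The tree of
cylinders of Guirardel and Levitt \cite{GL11} replaces them by a single tree;
for its use with free-by-cyclic groups see \cite{AM22}. We first explain how to
cut a system along a canonical tree.

\section{Cutting Along a Canonical Tree}

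Suppose $G$ and $G'$ act computably and cocompactly on bipartite trees $S$ and
$S'$, neither a point, preserving the types of vertices, and that long segments
have finite stabilizers. Suppose we can compute a vertex $\sigma(g)$ fixed by
each elliptic $g$ of infinite order, and for each edge $\varepsilon$ a finite
nonempty set $Z(\varepsilon)\subset G_\varepsilon$ of elements of infinite order.
We call these data \emph{canonical} if every admissible isomorphism induces an
isomorphism of trees respecting the types, $\sigma$ and $Z$.

Suppose that each node $x$ is placed at a vertex or edge $\sigma_x$ of $S$, and
that each orbit of edges carries a node. A node on an edge is regarded as lying
at both endpoints too. Let $\cA$ consist of the arrows $(x,g,y)$ for which $g$
takes a vertex of the first type at $y$ to one at $x$. Define $\cC$ likewise for
the second type, and $\cE$ for edges. By Bass--Serre theory, $G[X]$ is the
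pushout of $\cA\leftarrow\cE\to\cC$.

We call a system \emph{placed} if in addition each $w_i$ lies in $\cA$ or $\cC$,
each node on a vertex has $\sigma_x=\sigma(g_x)$, each node on an edge has
$g_x\in Z(\sigma_x)$, and the same holds for the primed data. Its solutions are
required to preserve $\cA$, $\cC$ and $\cE$. They are thus pairs of solutions on
$\cA$ and $\cC$ that agree on $\cE$ and satisfy a joint condition $L$.

\begin{lem}\label{cut}
Given canonical data, every system reduces by branching to placed systems.
\end{lem}

\begin{proof}
For a solution, write $\beta_x\colon S\to S'$ for the map induced by $\theta$,
followed by $z_x^{-1}$. We arrange that $\beta_x(\sigma_x)=\sigma_x'$ for all
$x$. If $g_x$ is elliptic, put $\sigma_x=\sigma(g_x)$ and
$\sigma'_x=\sigma(g_x')$.

If $g_x$ is hyperbolic, let $\sigma_x$ be an edge of its axis. Then
$\beta_x(\sigma_x)=(g_x')^k\sigma_x'$, where $\sigma_x'$ is one of the finitely
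many edges in a fundamental domain of the axis of $g'_x$. Branch on $\sigma_x'$
and replace $z_x$ by $z_x(g_x')^k$. This changes the vector by a linear function
of $k$, and we keep $k$ as a new coordinate. Now
\[ d(\sigma_x',(g_x')^{a_i}w_i'(g_y')^{b_i}\sigma_y')=d(\sigma_x,w_i\sigma_y). \]
By Lemma~\ref{exponents} we may branch so that all exponents at hyperbolic nodes
are constants, and absorb these into the $w_i'$. At each such node, keep the old
$g_x$ as an exact loop, choose a new $g_x\in Z(\sigma_x)$, and branch on
$g_x'\in Z(\sigma_x')$.

Now each $g_x'$ fixes $\sigma_x'$. So $\beta_x$ takes the path from $\sigma_x$ to
$w_i\sigma_y$ to the translate by $(g_x')^{a_i}$ of the path from $\sigma_x'$ to
$w_i'\sigma_y'$. Subdivide $w_i$ and $w_i'$ by putting a new node on each edge of
these paths, again branching on its loop $g'$. The first new arrow carries the
exponent $a_i$, the last carries $b_i$, and the other exponents are zero.
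Finally, add a node on each orbit of edges of $S$ and branch on its image in
$S'/G'$. Discard the branches in which the primed and unprimed data do not have
the same combinatorics.
\end{proof}

\section{The Tree of Cylinders}

\begin{lem}\label{elliptic}
If $\Gamma$ is nonelementary, edge stabilizers of one invariant splitting are
elliptic in every other.
\end{lem}

\begin{proof}
The group $G$ acts on $\partial\Gamma$, and an element $g$ fixing an edge
preserves each part of a partition into two nonempty open sets. Suppose $g$ is
hyperbolic in another invariant splitting. The half-spaces along its axis shrink
to points $\xi_+$ and $\xi_-$ of $\partial\Gamma$, and $g^n\xi\to\xi_+$ for all
$\xi\ne\xi_-$. So the part not containing $\xi_+$ is $\{\xi_-\}$. But
$\partial\Gamma$ has no isolated points.
\end{proof}

\begin{prop}\label{split}
Suppose $G$ and $G'$ have nonelementary kernels and come with invariant
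splittings. If Theorem~\ref{main} holds for the suspensions of smaller complexity
that they contain, then it holds for $G$ and $G'$.
\end{prop}

\begin{proof}
\emph{The tree.} Using (B), test whether some vertex group has an invariant
splitting relative to its incident edge groups. If so, find one and refine. The
factor system decreases, so this process ends with an invariant splitting $T$.
By Lemma~\ref{elliptic}, each vertex group of $T$ is elliptic in every invariant
splitting $U$. So $T$ maps equivariantly onto $U$, and each edge group of $U$ is
commensurable with one of $T$. In particular, the factor system of $T$ and the
commensurability classes of its edge groups do not depend on our choices.

A \emph{cylinder} $Y$ is the union of the edges whose stabilizers lie in one such
class. It is a subtree. Call a vertex $v$ \emph{large} if $\Gamma_v$ is infinite;
every other vertex lies in only one cylinder. Let $S$ be the bipartite tree
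recording incidences between large vertices and cylinders. It is canonical, since
$v\in Y$ exactly when $G_v$ contains a group in the class of $Y$. An element
fixing a segment $v,Y,v',Y',v''$ fixes edges of $T$ in two cylinders, so such
segments have finite stabilizers.

Choose elements $g_e\in G_e$, for all edges $e$ of $T$, with one common positive
value of $\chi$. Raise them to a common multiple of the root bounds of the vertex
groups. The resulting element depends only on the cylinder $Y$ containing $e$.
Call it $t_Y$. The stabilizer $C_Y$ of $Y$ is the centralizer of $t_Y$. Its
kernel is a fixed subgroup in $\Gamma$, so is quasiconvex \cite{Neu92}. Thus
$C_Y$ is a periodic suspension, and $V_Y=C_Y/\langle t_Y\rangle$ is a hyperbolic
group acting cocompactly on $Y$ with finite edge stabilizers. We can compute the
quotient graphs of groups of $Y$ and $S$ by deciding conjugacy and computing
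centralizers of the elements $t_Y$ in the vertex groups of $T$.

\emph{Part (C).} An element of infinite order that is hyperbolic in $S$ has
virtually cyclic centralizer. If it is elliptic, its fixed set is bounded, so its
centralizer fixes a vertex. Lemma~\ref{roots} applies. After passing to suitable
powers, we may therefore assume that admissible isomorphisms send the elements
$t_Y$ to the elements $t_{Y'}$.

\emph{Part (A).} If $S$ is a point, then $G$ is periodic. Otherwise let
$Z(\varepsilon)=\{t_Y\}$ for an edge $\varepsilon$ at $Y$. Let $g$ have infinite
order and be elliptic in $S$. If $g$ is commensurable with some $t_Y$, put
$\sigma(g)=Y$. If it is not, but is elliptic in $T$, it fixes a unique vertex of
$T$. This vertex is large, and we call it $\sigma(g)$. Otherwise $g$ fixes a
unique vertex $\sigma(g)=Y$ of $S$ and is hyperbolic in $Y$. Root bounds and the
conjugacy problem in the vertex groups of $T$ tell these cases apart.

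By Lemma~\ref{cut} we may assume the system is placed, with $\cA$ belonging to
the large vertices and $\cC$ to the cylinders. Solutions on $\cA$ preserve $\cE$
automatically, because an arrow of $\cA$ between nodes on edges lies in $\cE$
exactly when it intertwines their loops $t_Y$. By Proposition~\ref{periodic},
after branching, extendability over $\cC$ is expressed by a system on
$\cE\subset\cA$. Add it to the system on $\cA$ and solve by induction. Then
extend the solution and the generating symmetries over $\cC$, and adjoin
generators for the symmetries of $\cC$ that are trivial on $\cE$ and have zero
vector.

\emph{Part (B).} Let $h_1,\dots,h_r$ be the given elements. Those that are
elliptic in $T$ may be ignored. Call two large vertices of $Y$ \emph{linked} if
they are the two neighbors of $Y$ on a translate of the axis of some $h_j$ that
is hyperbolic in $S$. The classes of the equivalence relation so generated fall
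into finitely many $V_Y$-orbits and have computable finitely generated
stabilizers. We claim that the required splitting exists if and only if, for some
$Y$, one of the following holds.
\begin{enumerate}
\item[(a)] There are at least two classes, and one has finite stabilizer in
$V_Y$.
\item[(b)] $V_Y$ splits over a finite group relative to the stabilizers of the
classes and to the conjugates of the $h_j$ that lie in $C_Y$.
\end{enumerate}
Both conditions are decidable, by Theorem~\ref{DG}.

In case (b), replace the vertex $Y$ of $S$ by the given $V_Y$-tree, attaching all
members of a class at one vertex. In case (a), use a star instead: attach each
translate of the distinguished class at its own leaf, and all other classes at
the center. Do this equivariantly and collapse the edges of $S$. The $h_j$ become
elliptic, and $\Gamma$ acts with finite edge stabilizers and no fixed point.

Conversely, let $U$ be an invariant splitting in which the $h_j$ are elliptic.
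For $v$ large, let $u(v)$ be the vertex of $U$ fixed by $\Gamma_v$. The fixed
subtrees $U_Y$ of the various $t_Y$ share no edges, and $u(v)\in U_Y$ if
$v\in Y$. Along the axis of $h_j$ in $S$, the segments between successive points
$u(v)$ therefore concatenate without backtracking. Since $h_j$ is elliptic they
are degenerate, so $u$ is constant on classes.

Choose $Y$ such that $U_Y$ contains an edge. If $V_Y$ fixes no point of $U_Y$,
then (b) holds. Suppose it fixes $u_0$. If $u$ took at most one value on $Y$, we
could choose the map $T\to U$ to be constant on $Y$, and it would miss the edges
of $U_Y$. So there are two classes with different images. One of these images is
not $u_0$, and that class has finite stabilizer. Thus (a) holds.
\end{proof}

\chapter{Train Track Maps}\label{ch3}

Bestvina, Feighn and Handel \cite{BFH97} showed that the attracting lamination of
a fully irreducible automorphism of a free group has virtually cyclic stabilizer.
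We need an effective form of this rigidity that applies to every stratum. Our
method is desubstitution, which comes from symbolic dynamics \cite{Mos92,DL22}.

\section{Hierarchies and Leaves}

Let $t\in G$ map to the positive generator of $\chi(G)$. A \emph{train track map}
on a splitting $T$ of $\Gamma$ is a map $f\colon T\to T$ with
$f(\gamma x)=t\gamma t^{-1}f(x)$ that sends vertices to vertices and whose
iterates are injective on each edge. It is \emph{irreducible} if its transition
matrix on orbits of edges is.

\begin{thm}[Lyman {\cite[Chapter 3]{Lym20}}, \cite{Lym22}]\label{TT}
Suppose the factor system of a nontrivial splitting $T_0$ of $\Gamma$ is
$G$-invariant. Then there is an irreducible train track map on a nontrivial
splitting $T$ in which the vertex groups of $T_0$ are elliptic.
\end{thm}

If the Perron--Frobenius eigenvalue $\lambda$ equals $1$, then $f$ is an
automorphism and gives an invariant splitting. Otherwise $f$ is
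\emph{expanding}, and we metrize $T$ so that $f$ stretches each edge by
$\lambda$.

Apply the theorem to a Stallings--Dunwoody splitting of $\Gamma$, then to the
suspensions of those vertex groups of $T$ that have more than one end, and so on.
The result is a finite \emph{hierarchy}, whose trees we call \emph{levels}. The
vertex groups reached after a given number of steps form a $G$-invariant factor
system, and by refinement all edges of all levels are edges of one splitting of
$\Gamma$.

A hierarchy can be found by search, since the train track property is decidable.
Indeed, edge groups are finite, so $f$ is injective on the directions lying in
periodic orbits of oriented edges. Hence two directions that are ever identified
are identified within as many steps as there are such orbits, periodic or not.

Fix an expanding level $f\colon T\to T$, for a subgroup $A\le\Gamma$ and an
element $t$. A \emph{$k$-tile} is a path $f^k(e)$, with $e$ an edge. Lying in a
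common tile generates an equivalence relation on edges. Its classes span
subtrees, called \emph{components}. We write $A_c$ for the stabilizer in $A$ of a
component $c$. A \emph{leaf} is a line in $T$ each of whose segments lies in a
tile. We view it also as a line in $\partial\Gamma$.

After replacing $f$ and $t$ by powers, the orbits of edges fall into blocks such
that $f(e)$ stays in the block of $e$ and crosses every orbit of that block in
its interior. Components are unchanged. Until the end of the next section we make
this replacement, fix $c$, and consider only the block of $c$. We have the
following facts.
\begin{enumerate}
\item[(L1)] Every tile lies in a leaf. As $f$ is a quasi-isometry, it permutes
the leaves, so each leaf is a concatenation of $k$-tiles for every $k$.
\item[(L2)] Translates of any given leaf segment occur in all leaves with bounded
gaps.
\item[(L3)] If a leaf crosses an edge of some splitting of $\Gamma$, so does
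every line of $T$ containing a suitable segment of that leaf. This is because
crossing is an open condition.
\item[(L4)] There is $w\in A_c$ such that the axis of $t^kwt^{-k}$ contains a
$k$-tile in each period, for all $k\geq0$. Take $w$ to carry an edge of a leaf in
$c$ to a later edge of that leaf, with the same orientation.
\end{enumerate}

\begin{lem}\label{carried}
Let $U$ be a splitting of $\Gamma$ with $G$-invariant factor system. Then $A_c$
is elliptic in $U$ if and only if no leaf crosses an edge of $U$. This is always
the case if $U$ is an invariant splitting.
\end{lem}

\begin{proof}
If a leaf crosses an edge, then by (L2)--(L4) the translation length of
$t^kwt^{-k}$ in $U$ tends to infinity. This is impossible if $w$ is elliptic or
$U$ is invariant.

Otherwise each leaf lies in the boundary of a unique vertex group. If two leaves
share an edge, their images under $t^k$ share a $k$-tile, and so travel together
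for a long time in $\Gamma$. Distinct vertex groups have uniformly bounded coarse
intersections. So for large $k$ these images belong to the same vertex group, and
by invariance so do the original leaves. Thus all leaves in $c$ belong to one
vertex group, and $A_c$ fixes that vertex.
\end{proof}

\begin{lem}\label{match}
Any hierarchy for $G$ has, up to conjugation in $G$, an expanding level $T'$ such
that each leaf of $T$ is a leaf of a $\Gamma$-translate of $T'$. If the edges of
the two kinds crossed by a leaf are ordered by position, then runs of edges of
one kind have uniformly bounded length.
\end{lem}

\begin{proof}
One-ended groups have connected boundary, so their boundaries contain no leaf.
Consider the first step of the hierarchy at which some leaf crosses an edge, say
an edge of $T'$. By (L2) and (L3), every leaf crosses translates of that edge,
with gaps of bounded length in $T$. So it is a line in a translate of $T'$. By
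Lemma~\ref{carried} and its proof, $w$ preserves the translate containing the
leaves in $c$.

For infinitely many $k$, the element $t^k$ differs from a power of $t'$ by an
element of $\Gamma$. For these $k$, a period of the axis of $t^kwt^{-k}$ in the
relevant translate of $T'$ is a concatenation of a bounded number of subsegments
of tiles of $f'$. On the other hand, by (L2)--(L4) it contains arbitrarily many
disjoint translates of any given $T'$-segment of a leaf. So each such segment
lies in a tile of $f'$. Hence $f'$ is expanding and our leaves are leaves for
$f'$. Applying (L2) and (L3) to $f'$ bounds the remaining runs.
\end{proof}

\section{Pinned Tuples}

A finite tuple is \emph{pinned} if it lies in $A_c$ for a component $c$ of an
expanding level of a chosen hierarchy. Pinned tuples can be enumerated.

\begin{prop}\label{pin}
Given a pinned tuple $\bs$ and a suspension $G'$, one can compute a finite set of
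tuples that contains a $G'$-conjugate of $\theta(\bs)$ for every admissible
isomorphism $\theta\colon G\to G'$.
\end{prop}

\begin{proof}
Compute a hierarchy for $G'$. Given $\theta$, use it to identify $G$ with $G'$,
and let $T'$ be the level given by Lemma~\ref{match}. There are finitely many
possibilities for this level, and we treat each. Extend $f'$ to the disjoint
union of the $\Gamma$-translates of $T'$, still denoted $T'$, and let $\lambda$
be its stretch factor. Constants depending on $\theta$ will appear below, but not
in the final bound.

\emph{Desubstitution.} From a homotopy inverse of $f'$, compute $C$ such that
points with the same image under $f'$ are at distance at most $C$. Suppose two
leaves of $T'$ share the segment of radius $R>\lambda C$ about a point $x$. Its
preimages in the two preimage leaves have $C$-close endpoints, so they coincide
outside the $C$-neighborhoods of their ends. Since $f'$ is injective on leaves,
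the two preimages of $x$ are equal, and the preimage leaves share the segment of
radius $R/\lambda-C$ about this point. Fix $r>C\lambda/(\lambda-1)$. Iterating,
we find:
\begin{quote}
$(*)$ If two leaves share the segment of radius $r\lambda^j$ about $x$, then $x$
has the same preimage under $(f')^j$ along both.
\end{quote}

\emph{Comparing scales.} Leaves containing a given segment $\rho$ of $T$ travel
together in $\Gamma$ between the positions of its first and last edges. They
therefore cross the same edges of $T'$ there, except near the two ends. So we can
assign to each long $\rho$, equivariantly, an oriented segment $\rho^\flat$ of
$T'$ lying in every leaf that contains $\rho$. By Lemma~\ref{match}, this
assignment respects concatenation up to a bounded error, and the length of
$\rho^\flat$ tends to infinity with that of $\rho$.

Let $m_k(e)$ be the length of $f^k(e)^\flat$, and let $M$ bound the number of
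edges in each $f(e)$. Then $m_k(e)\to\infty$ and
\[ m_k(e)=\sum_{e_1\subset f(e)}m_{k-1}(e_1)+O(1). \]
Every orbit of the block occurs in the sum. So for large $k$, with
$\mu=\min_e m_k(e)$, we have $\max_e m_k(e)\le2M\mu$. Fix such a $k$ with $\mu$
much larger than $r$ and all the errors, and choose $j\ge0$ with
$3r\lambda^j\le\mu<3r\lambda^{j+1}$.

Choose equivariantly a point $x(e)$, not a vertex, very near the middle of
$f^k(e)^\flat$. Let $y(e)$ be its preimage under $(f')^j$ along a leaf containing
$f^k(e)$. By $(*)$ this does not depend on the leaf. The map $y$ is equivariant
for the restriction to $A$ of the isomorphism $\theta_1$ obtained by following
$\theta$ with conjugation by $(t')^{-j}t^k$. It sends the successive edges of a
leaf of $T$ to points lying in order on a leaf of $T'$, with gaps at most
\[ 3M\mu/\lambda^j\le 9Mr\lambda . \]
This bound is computable and independent of $\theta$.

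\emph{The finite set.} Let $\Xi_n$ be the graph whose vertices are the edges of
$T$, two being adjacent if they lie in a common $n$-tile. Define $\Xi_n'$
likewise. These graphs are computable and locally finite, with finite vertex
stabilizers and finitely many orbits. Fix an edge $e_0$ of $c$. Find $n$ and $q$
such that each entry of $\bs$ moves $e_0$ a distance at most $q$ in $\Xi_n$.

Compute $n'$ such that every $n'$-tile of $T'$ is longer than
$(2M^{n+1}+2)\cdot9Mr\lambda$. By (L1), some $n'$-tile contains the points $y(e)$
for $2M^{n+1}$ successive edges of a leaf. These edges include a whole
$(n+1)$-tile, and hence a translate of every $n$-tile. So sending $e$ to the edge
containing $y(e)$ does not increase distances from $\Xi_n$ to $\Xi'_{n'}$.
Therefore all entries of $\theta_1(\bs)$ move one vertex of $\Xi'_{n'}$ at most
$q$. After a conjugation this vertex is one of finitely many, and there are
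finitely many such tuples, which we can list.
\end{proof}

\section{Peripheral Structures}

Let $\cF$ be the factor system of a splitting $T$ of $\Gamma$, and suppose it is
$G$-invariant. Call a suspension $K\le G$ \emph{layered} if its kernel is
elliptic in $T$ or, recursively, if it has an invariant splitting with layered
vertex groups.

We use a theorem of Dahmani and Krishna \cite[Sections 1 and 2]{DK23}. Let an
automorphism of a finitely generated group preserve a free factor system, and
measure growth in a Bass--Serre tree for that system. Then the maximal
polynomially growing subgroups form a malnormal family with finitely many
conjugacy classes, and the mapping torus is hyperbolic relative to their
suspensions. These subgroups are obtained by passing repeatedly to point
stabilizers in limit trees with trivial arc stabilizers. So the proper ones have
smaller Kurosh rank relative to the system \cite[Section 4]{Hor17}.

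\begin{lem}\label{peripheral}
The group $G$ is hyperbolic relative to a unique conjugation-invariant family
$\cP(\cF)$ of layered suspensions with infinite kernels such that the members of
$\cF$ are parabolic. This family is computable. Either it is $\{G\}$, or its
members have smaller complexity.
\end{lem}

\begin{proof}
Apply the theorem just quoted to a torsion-free subgroup of finite index in
$\Gamma$ and a power of the monodromy that preserves it. Passing to
commensurators gives a relatively hyperbolic structure on $G$. By malnormality, a
polynomially growing subgroup contains at most one of its own conjugacy classes
of each factor. So the bound on relative Kurosh ranks gives the assertion about
complexity. If a peripheral kernel is not elliptic in $T$, apply Theorem~\ref{TT}
to its minimal subtree. Polynomial growth forces $\lambda=1$, so we get an
invariant splitting. By induction the peripheral subgroups are layered.

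For uniqueness, we show that a layered $K$ with infinite kernel is parabolic in
any structure in which $\cF$ is. If the kernel is elliptic, $K$ normalizes an
infinite parabolic group. Otherwise consider the invariant splitting of $K$. If
some vertex has infinite kernel, its stabilizer is parabolic by induction. As
edge groups are infinite, all vertex groups then fix the same unique parabolic
point, and so does $K$. If all vertices have finite kernel, then $K$
commensurates an infinite cyclic subgroup without being virtually cyclic, and is
again parabolic.

Being layered can be verified by exhibiting splittings. There is an algorithm
that halts exactly when $G$ is hyperbolic relative to given finitely generated
subgroups, and then returns a relative isoperimetric constant \cite{DG13}. So we
can find $\cP(\cF)$ by search.
\end{proof}

We regard $\cP=\cP(\cF)$ as a $G$-set with stabilizers $G_p$. For a tuple $\bs$,
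let $P_0\subset\cP$ be the finite set of points fixed by an entry of $\bs$ of
infinite order. Let $\Delta$ be the graph with vertex set $G\sqcup\cP$ and with
edges from $g$ to $gs$ and to $gp$, labeled by $s\in\bs$ and $p\in P_0$.

\begin{dfn}
A \emph{skeleton} for $G$ consists of the following.
\begin{enumerate}
\item Finitely many pinned tuples such that $\cP=\cP(\cF)\ne\{G\}$, where $\cF$
is the least $G$-invariant factor system in which the groups they generate are
elliptic.
\item A pinned tuple $\bs$ for which $\Delta$ is connected. If $\bs$ generates
$\Gamma$, we first append a stable letter to it.
\end{enumerate}
\end{dfn}

The system $\cF$ is computable: keep adding images of the tuples under the
monodromy, and apply Theorem~\ref{DG}, until the factor system is invariant.
Connectedness of $\Delta$ is verified by finding finitely many paths. So if a
skeleton exists, we can find one.

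Suppose $\Gamma$ is nonelementary. Given a skeleton and $G'$,
Proposition~\ref{pin} and Lemma~\ref{peripheral} provide a finite list containing
$(\theta(\bs),\theta(\cP))$, up to conjugacy, for every admissible $\theta$. An
appended stable letter causes no trouble, since $\theta|_\Gamma$ determines its
image up to the finite center of $\Gamma'$.

\begin{prop}\label{dichotomy}
If $\Gamma$ has infinitely many ends and $G$ has no invariant splitting, then $G$
has a skeleton.
\end{prop}

\begin{proof}
The top level $f\colon T\to T$ of the hierarchy is expanding, and $f$ maps
components into components. Let $\cK$ consist of the stabilizers $\Gamma_c$ of
all components of $T$, and of all $G$-conjugates of the groups $A_c$ from lower
levels.

\emph{There is no nontrivial splitting relative to $\cK$.} Conjugation by $t$
carries each member of $\cK$ into a member of $\cK$. So it carries $\cF(\cK)$
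into itself, and hence onto itself, because chains are bounded. If there were
such a splitting, Theorem~\ref{TT} would give a train track map on a splitting
$T^*$ in which $\cK$ is elliptic, and this map would be expanding. By
Lemma~\ref{match}, a leaf of $T^*$ would be, up to conjugation, a leaf of some
level of our hierarchy. It crosses edges of $T^*$, which contradicts
Lemma~\ref{carried}.

\emph{The incidence tree.} Components are subtrees that cover $T$ and share no
edges. So the graph of incidences between components and vertices of $T$ is a
tree. Suppose that $v$ lies in two components, and that
$\Gamma_v\cap\Gamma_c$ is finite for one of them. Collapse all other orbits of
edges of the incidence tree. By minimality some axis in $T$ leaves $c$ at $v$, so
we obtain a nontrivial splitting relative to $\cK$, a contradiction. Therefore
the incidences between components and vertices with infinite stabilizer form a
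tree $S_0$, all of whose edge stabilizers are infinite. The map $f$ induces a
simplicial self-map of $S_0$.

\emph{The factor system.} No $\Gamma_v$ splits relative to its incident edge
groups in $S_0$ and the lower members of $\cK$ that it contains. Otherwise we
could refine $S_0$ and collapse its old edges to get a splitting relative to
$\cK$. So the factor system $\cF$ of $T$ is the least one in which these
subgroups are elliptic. As chains are bounded, finitely many finitely generated
subgroups of them suffice, and these are conjugate to groups generated by pinned
tuples. Since $f$ is expanding, $\cP=\cP(\cF)\ne\{G\}$.

\emph{Connectedness.} Write $p(v)\in\cP$ for the point fixed by $\Gamma_v$. We
first show that for each $p\in\cP$, the group $\Gamma_p$ has infinite
intersection with some $\Gamma_c$. This is clear if $p=p(v)$. In general, take
$\gamma\in\Gamma_p$ of infinite order and $g\in G_p$ with $\chi(g)>0$. The
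translation length of $g^k\gamma g^{-k}$ in $S_0$ does not increase with $k$. If
it reaches zero, we are done. Otherwise we may assume it is constant, so that the
self-map of $S_0$ corresponding to $g$ takes each axis onto the next. For a
vertex $v$ of $T$ on the first axis, all the $g^kv$ then lie in the minimal
$\Gamma_p$-subtree. Two of them are in the same $\Gamma_p$-orbit. So
$G_p\cap G_v$ is infinite and $p=p(v)$.

Fix a component $c_0$. By irreducibility each $\Gamma_c$ is $G$-conjugate into
$\Gamma_{c_0}$. Join a coset $g\Gamma_{c_0}$ to $p\in\cP$ if
$g\Gamma_{c_0}g^{-1}\cap\Gamma_p$ is infinite. We have shown that every $p$ has a
neighbor. If $S_0$ is not a point, it maps to this graph. So one connected
component contains the $G$-invariant set of all $p(v)$, and it follows that the
graph is connected. Since $G$ is finitely generated, $\Delta$ is connected for a
large enough tuple $\bs$ in $\Gamma_{c_0}$. If $S_0$ is a point, then
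$\Gamma_{c_0}=\Gamma$, and we take $\bs$ to generate $\Gamma$ and to include an
element of infinite order from each conjugacy class of groups $\Gamma_p$.
\end{proof}

\section{Passing to the Peripheral Subgroups}

Suppose $\Delta$ is connected. Since $G$ is finitely presented and the $G_p$ are
finitely generated, $\Delta$ becomes simply connected when discs are attached
along finitely many orbits of embedded cycles. We can compute such \emph{defining
cycles} from a presentation, by cutting closed paths at repeated vertices.

\begin{prop}\label{rigid}
Let $G$ be hyperbolic relative to a family $\cP$ of suspensions, and let $\bs$ be
a tuple with $\Delta$ connected. Suppose we have a finite list of pairs
$(\bs',\cP')$, each $\cP'$ being such a family for $G'$, that contains
$(\theta(\bs),\theta(\cP))$ up to conjugacy for every admissible $\theta$. If (A)
and (C) hold for the peripheral subgroups, then (A) holds for systems from $G$ to
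$G'$, and (C) holds for $G$.
\end{prop}

\begin{proof}
Part (C) follows from Lemma~\ref{roots}. For (A), add a base node $o$ with
$z_o=1$, and branch so that $\theta(\bs)=\bs'$ and $\theta(\cP)=\cP'$. Define
$\Delta'$ from $\bs'$, with additional edges for a generating set of $G'$. We may
discard the branch unless $P_0'$ meets every orbit of $\cP'$. Then $\theta$
induces a label-preserving embedding $\Delta\to\Delta'$.

The graph $\Delta'$ is a coned-off Cayley graph. The isoperimetric constant of
\cite{DG13} gives a hyperbolicity constant for it. It also bounds the word length
of the peripheral elements read along an embedded cycle, linearly in the length
of the cycle \cite[Lemma 2.27]{Osi06}. So we can list the embedded cycles of
given length through an edge. Comparing with one fixed path gives:
\begin{quote}
$(**)$ The embedded paths of a given length between two given vertices of
$\Delta'$ form a finite computable set.
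\end{quote}
In particular distances are computable. An element of infinite order is parabolic
or loxodromic, and a parallel search tells which.

\emph{Loxodromic nodes.} Let $g=g_x$ and $g'=g_x'$ be loxodromic, and put
$z=z_x$. The element $g'$ moves the vertex $z^{-1}$ at most $d_\Delta(1,g)$. So
$z^{-1}$ is within a computable distance $D$ of $\langle g'\rangle$. As in
Lemma~\ref{cut}, multiply $z$ by a power of $g'$, recorded as a new coordinate,
so that a geodesic $\eta$ from $1$ to $z^{-1}$ has length at most $D$.

Choose $m$ with $d(1,(g')^m)>2D$, and an embedded path $\rho$ from $1$ to $g^m$
in $\Delta$. Then $z^{-1}\theta(\rho)$ is an embedded path joining the disjoint
paths $\eta$ and $(g')^m\eta$. A shortest subpath joining them extends along them
to an embedded path from $1$ to $(g')^m$, of length at most $2D+|\rho|$. This
path contains $z^{-1}\theta(b)$ for some vertex $b\in G$ of $\rho$. By $(**)$ we
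may branch on $b$ and on $z^{-1}\theta(b)$. This makes the arrow $(x,b,o)$ exact.

Use these exact arrows to identify all loxodromic nodes with $o$. Put
$\sigma_o=\sigma_o'=1$, and for a parabolic node let $\sigma_x$ and $\sigma_x'$
be the fixed points of $g_x$ and $g_x'$. For each arrow,
\[ d(\sigma_x',\beta(w_i)\sigma_y')\le d_\Delta(\sigma_x,w_i\sigma_y). \]
So by Lemma~\ref{exponents} we may branch to remove all exponents of loxodromic
elements. Their loops $g_x$ become exact loops at $o$.

\emph{Arrows and relations.} Add a node for each $p\in P_0$, with $\sigma_p=p$
and with $g_p$ an entry of $\bs$ of infinite order fixing $p$. Join it to $o$ by
an exact arrow labeled $1$. Let $\Pi$ be the groupoid of arrows $(x,g,y)$ with
$x,y\ne o$ and $g\sigma_y=\sigma_x$. Its vertex groups are the peripheral
subgroups.

A path in $\Delta$ from $\sigma_x$ to $w\sigma_y$ spells a factorization of $w$
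into arrows of $\Pi$, entries of $\bs$, exact arrows between $o$ and $P_0$, and
their inverses. Choose an embedded such path for each $w_i$. Its image under
$\theta$, translated by $(z_x(g_x')^{a_i})^{-1}$, is an embedded path from
$\sigma_x'$ to $w_i'\sigma_y'$ with the same labels. By $(**)$ we may branch on
it. The equation for $w_i$ then says that $\beta$ matches the factors lying in
$\Pi$, the first and last carrying the exponents. In the same way, branch on the
image of each defining cycle, translated to pass through $1$, and make its
factors in $\Pi$ exact. Require also that the nodes of $P_0$ have the same height
as $o$. We obtain a system on $\Pi$, which we can solve.

The whole groupoid is generated by $\Pi$, by $\bs$, and by the arrows from $o$ to
$P_0$, subject to the defining cycles. So each solution on $\Pi$ extends uniquely
to a homomorphism satisfying \eqref{eq}, and each symmetry on $\Pi$ extends to an
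automorphism. Thus either all these homomorphisms are isomorphisms or none is.
Test one of them. This is possible by Theorem~\ref{DG}, applied to a generating
tuple of $\Gamma$ and its image, after checking that $\chi(G)=\chi(G')$.
\end{proof}

\begin{prop}\label{rigidB}
If $G$ has a skeleton and (B) holds for its peripheral subgroups, then (B) holds
for $G$.
\end{prop}

\begin{proof}
Let $h_1,\dots,h_r$ be given. Elements of finite order may be ignored. For each
loxodromic $h_j$, find an embedded line in $\Delta$ invariant under a power of
$h_j$. To do so, project a path from $1$ to $h_j$ to
$\Delta/\langle h_j\rangle$, and lift an embedded cycle in its image that
represents a nontrivial power of $h_j$.

Call two edges at $p\in\cP$ \emph{linked} if they are consecutive in a translate
of one of these lines or of a defining cycle. The resulting equivalence classes
fall into finitely many $G_p$-orbits and have computable finitely generated
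stabilizers. We claim that the required splitting exists if and only if some
$G_p$ has an invariant splitting relative to these stabilizers and to the
conjugates of the $h_j$ that it contains.

Given such a splitting of $G_p$, replace $p$ equivariantly by its tree, attaching
all edges of a class at one vertex. The discs on the defining cycles are still
attached, they avoid the new edges, and the complex is still simply connected.
Collapsing everything but the new edges therefore yields a tree. The $h_j$ are
elliptic in it, and its minimal subtree is an invariant splitting.

Conversely, let $U$ be an invariant splitting in which the $h_j$ are elliptic. By
Lemma~\ref{carried}, $\bs$ does not generate $\Gamma$ and fixes a vertex $u$. Let
$U_p$ be the minimal subtree, or the fixed vertex, of $\Gamma_p$. If $g$ is
adjacent to $p$ in $\Delta$, then $gu$ is the unique fixed point of an element of
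$\Gamma_p$, so $gu\in U_p$.

An edge $e$ of $U$ lies in only finitely many $U_p$, because $\Gamma_e$ is finite
and each $U_p/\Gamma_p$ is finite. So the infinite group $G_e$ virtually fixes
each such $p$, and there is at most one. Under $g\mapsto gu$, an embedded cycle
or line in $\Delta$ thus becomes a path without backtracking. For our cycles and
lines this path must be constant. Hence $g\mapsto gu$ is constant on each class,
and the stabilizers of the classes are elliptic. Finally, if every $U_p$ were a
point, connectedness of $\Delta$ would make $G$ fix $u$. So some $U_p$ is an
invariant splitting of $G_p$ of the required kind.
\end{proof}

\chapter{Hyperbolic Groups}\label{ch4}

The last two chapters reduce Theorem~\ref{main} to one-ended kernels. For these
we use the JSJ decomposition, whose pieces are periodic or virtually free.
Gathering periodic pieces into blocks is also a step in Martino's work
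\cite{Mar26}.

\section{One-Ended Groups}

\begin{prop}\label{oneended}
If Theorem~\ref{main} holds for virtually free kernels, then it holds for
one-ended kernels.
\end{prop}

\begin{proof}
There are no invariant splittings, so (B) is trivial.

\emph{The tree.} If $\Gamma$ is virtually a closed surface group, start with a
point. Otherwise start with Bowditch's canonical JSJ tree \cite{Bow98}. The
alternative is decidable and the tree is computable \cite{Bar18}. We use its
bipartite form: each edge joins an \emph{elementary} vertex, which has finite
valence and maximal two-ended stabilizer in $\Gamma$, to a nonelementary vertex.
Distinct edges at a nonelementary vertex have incommensurable stabilizers in
$\Gamma$.

A nonelementary vertex $v$ is rigid or virtually a surface. If it is rigid, the
monodromy has finite order on it (see \cite{GL15}), so $G_v$ is periodic. At a
surface vertex, compute the canonical Nielsen--Thurston reduction system on a
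characteristic finite cover \cite{BH95,BW16}. Refine by the tree dual to its
lifts, with an elementary vertex for each lift. Now every nonelementary vertex is
periodic, with a central element $t_v$, or pseudo-Anosov.

Identify two periodic nonelementary vertices whenever they have a common neighbor
and their elements $t_v$ are commensurable, folding the two edges. The stabilizer
of a new vertex commensurates $t_v$, so it is again periodic. We obtain a
computable canonical tree $S$.

If $S$ is a point, then either Proposition~\ref{periodic} applies, or $G$ is
virtually a closed hyperbolic $3$-manifold group. In the second case $\out(G)$ is
finite, and Theorem~\ref{DG} lists the isomorphisms to $G'$ up to conjugacy.
Apply Proposition~\ref{rigid} with $\cP$ empty.

Otherwise, suppose an element $g$ of infinite order fixes two edges at a
nonelementary vertex $v$. Then $v$ is not pseudo-Anosov, since distinct cusp
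groups have finite intersection. So $v$ is periodic, and $g$ is commensurable
with $t_v$. Because of the folding, this cannot happen at two nonelementary
vertices with a common neighbor. Hence long segments have finite stabilizers, and
(C) follows from Lemma~\ref{roots}.

\emph{Part (A).} For $g$ elliptic of infinite order, put $\sigma(g)=v$ if $g$ is
commensurable with some $t_v$. If not, and a power of $g$ fixes an elementary
vertex, let $\sigma(g)$ be that vertex, which is unique. Otherwise let
$\sigma(g)$ be the only vertex fixed by $g$. To decide between these cases, we
need to know whether an element of $G_v$ has a power conjugate into an incident
edge group. For periodic $v$, this is a question about two-ended subgroups of the
hyperbolic group $G_v/\langle t_v\rangle$. For pseudo-Anosov $v$, it asks whether
the element is parabolic. Let $Z(\varepsilon)$ consist of the elements of least
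positive translation length in the two-ended group $\Gamma_\varepsilon$.

By Lemma~\ref{cut} we may assume the system is placed. Every vertex group is
periodic or has virtually free kernel, so we can solve the systems on $\cA$ and
$\cC$. At nonelementary vertices solutions preserve $\cE$ automatically, since an
edge there is determined by any element of $Z(\varepsilon)$. At elementary
vertices, preserving $\cE$ is a finite index condition.

It remains to make the two solutions agree on $\cE$. The vertex groups of $\cE$
have two-ended kernels, so its admissible automorphisms form a
polycyclic-by-finite group. On each side, the symmetries that are trivial on
$\cE$ and have zero vector are the symmetries of another system, in which
generators of $\cE$ are exact. So agreement on $\cE$, together with the joint
condition $L$, is a polycyclic condition, and we can impose it.
\end{proof}

\section{Proof of the Main Theorem}

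\begin{proof}[Proof of Theorem~\ref{main}]
We argue by induction on the larger of the complexities of $\Gamma$ and
$\Gamma'$. We run the induction twice, first for virtually free kernels and then
in general. In the first run, every kernel that arises is a finitely generated
subgroup of a virtually free group, so none is one-ended.

Compute the numbers of ends. If they differ, a system has no solution. Finite and
two-ended kernels are covered by Lemma~\ref{elementary}. In the second run,
one-ended kernels are covered by Proposition~\ref{oneended}.

Suppose there are infinitely many ends. For each of $G$ and $G'$, search in
parallel for an invariant splitting and for a skeleton. By
Proposition~\ref{dichotomy} one is found. In the first case
Proposition~\ref{split} gives (B) and (C). In the second, the peripheral
subgroups have smaller complexity, and Proposition~\ref{rigidB} and
Lemma~\ref{roots} give (B) and (C).

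In particular we learn which of $G$ and $G'$ have invariant splittings. If
exactly one does, a system has no solution. If both do, find splittings and apply
Proposition~\ref{split}. If neither does, we have a skeleton for $G$. It provides
the finite list required in Proposition~\ref{rigid}, from which we discard the
pairs with $\cP'=\{G'\}$. This proves (A).
\end{proof}

\begin{proof}[Proof of Theorems \ref{T1} and \ref{T2}]
Let $G=\Gamma\rtimes_\Phi\langle t\rangle$ and
$G'=\Gamma\rtimes_\Psi\langle t'\rangle$. An automorphism of $\Gamma$ extends to
an admissible isomorphism exactly when it conjugates $\Phi$ to $\Psi$ in
$\out(\Gamma)$. So the system with no nodes decides conjugacy. When $\Psi=\Phi$,
its symmetries and the class of $\Phi$ generate the centralizer. For
$\aut(\Gamma)$, use one node with $g_x=t$ and $g_x'=t'$.

For Theorem~\ref{T2}, add a node of height zero for each $\mathbf u_i$ that
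generates an infinite group. Let $g_x$ be a word of infinite order in
$\mathbf u_i$, and make the entries of $\mathbf u_i$ exact loops. Tuples that
generate finite groups impose finite index conditions, since $\Gamma$ has
finitely many conjugacy classes of finite subgroups.
\end{proof}

\begin{proof}[Proof of Corollary \ref{C1}]
We noted after Theorem~\ref{main} that (A) decides conjugacy and computes
centralizers for elements of infinite order in $G$. Elements of finite order lie
in finitely many conjugacy classes of $\Gamma$, which $\Phi$ permutes. Two
elements $u,v\in\Gamma$ are twisted conjugate exactly when $ut$ and $vt$ are
conjugate in $G$. Finally, the centralizer of $t$ is the direct product of
$\langle t\rangle$ and the fixed subgroup of $\Phi$.
\end{proof}

\chapter*{Questions and Problems}

We used a torsion-free subgroup of finite index to define the complexity and to
quote the theorem of Dahmani and Krishna. We have not removed this hypothesis.

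\begin{question}
Do Lemma~\ref{peripheral} and Theorem~\ref{T1} hold, with a suitable complexity,
for hyperbolic groups that are not assumed virtually torsion-free?
\end{question}

Our algorithms rely on unbounded searches, and they treat one automorphism at a
time.

\begin{question}
How fast does conjugator length grow in $\out(\Gamma)$, for example in
$\out(W_n)$?
\end{question}

\begin{question}
Is the simultaneous conjugacy problem solvable in $\out(\Gamma)$?
\end{question}

\begin{thebibliography}{BMMV06}
\small
\bibitem[AGHW26]{AGHW26} N. Andrew, Y. Guerch, C. Horbez and R. D. Wade.
Finiteness properties of centralisers in $\out(F_N)$ and automorphisms of
free-by-cyclic groups. arXiv:2611.04581.
\bibitem[AM22]{AM22} N. Andrew and A. Martino. Free-by-cyclic groups,
automorphisms and actions on nearly canonical trees. \emph{J. Algebra} 604, 2022.
\bibitem[Bar18]{Bar18} B. Barrett. Computing JSJ decompositions of hyperbolic
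groups. \emph{J. Topol.} 11, 2018.
\bibitem[Bar25]{Bar25} G. Bartlett. The conjugacy problem in $\out(F_m)$ when the
polynomial restrictions are non-growing. arXiv:2507.13050.
\bibitem[BCRS91]{BCRS91} G. Baumslag, F. Cannonito, D. Robinson and D. Segal. The
algorithmic theory of polycyclic-by-finite groups. \emph{J. Algebra} 142, 1991.
\bibitem[BFH97]{BFH97} M. Bestvina, M. Feighn and M. Handel. Laminations, trees,
and irreducible automorphisms of free groups. \emph{Geom. Funct. Anal.} 7, 1997.
\bibitem[BH92]{BH92} M. Bestvina and M. Handel. Train tracks and automorphisms of
free groups. \emph{Ann. of Math.} 135, 1992.
\bibitem[BH95]{BH95} M. Bestvina and M. Handel. Train-tracks for surface
homeomorphisms. \emph{Topology} 34, 1995.
\bibitem[BM16]{BM16} O. Bogopolski and O. Maslakova. An algorithm for finding a
basis of the fixed point subgroup of an automorphism of a free group.
\emph{Internat. J. Algebra Comput.} 26, 2016.
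\bibitem[BMMV06]{BMMV06} O. Bogopolski, A. Martino, O. Maslakova and E. Ventura.
The conjugacy problem is solvable in free-by-cyclic groups.
\emph{Bull. London Math. Soc.} 38, 2006.
\bibitem[Bow98]{Bow98} B. H. Bowditch. Cut points and canonical splittings of
hyperbolic groups. \emph{Acta Math.} 180, 1998.
\bibitem[BV06]{BV06} M. R. Bridson and K. Vogtmann. Automorphism groups of free
groups, surface groups and free abelian groups. arXiv:math/0507612.
\bibitem[BW16]{BW16} M. Bell and R. Webb. Polynomial-time algorithms for the
curve graph. Preprint, 2016.
\bibitem[Dah16]{Dah16} F. Dahmani. On suspensions and conjugacy of hyperbolic
automorphisms. \emph{Trans. Amer. Math. Soc.} 368, 2016.
\bibitem[DFMT23]{DFMT23} F. Dahmani, S. Francaviglia, A. Martino and N. Touikan.
The conjugacy problem for $\out(F_3)$. arXiv:2311.04010.
\bibitem[DG11]{DG11} F. Dahmani and V. Guirardel. The isomorphism problem for all
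hyperbolic groups. \emph{Geom. Funct. Anal.} 21, 2011.
\bibitem[DG13]{DG13} F. Dahmani and V. Guirardel. Presenting parabolic subgroups.
\emph{Algebr. Geom. Topol.} 13, 2013.
\bibitem[DK23]{DK23} F. Dahmani and S. Krishna M S. Relative hyperbolicity of
hyperbolic-by-cyclic groups. \emph{Groups Geom. Dyn.} 17, 2023.
\bibitem[DL22]{DL22} F. Durand and J. Leroy. Decidability of the isomorphism and
the factorization between minimal substitution subshifts.
\emph{Discrete Anal.}, 2022.
\bibitem[DT21]{DT21} F. Dahmani and N. Touikan. Reducing the conjugacy problem
for relatively hyperbolic automorphisms to peripheral components.
arXiv:2103.16602.
\bibitem[DT23]{DT23} F. Dahmani and N. Touikan. Unipotent linear suspensions of
free groups. arXiv:2305.11274.
\bibitem[FH19]{FH19} M. Feighn and M. Handel. The conjugacy problem for UPG
elements of $\out(F_n)$. arXiv:1906.04147.
\bibitem[GL11]{GL11} V. Guirardel and G. Levitt. Trees of cylinders and canonical
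splittings. \emph{Geom. Topol.} 15, 2011.
\bibitem[GL15]{GL15} V. Guirardel and G. Levitt. Splittings and automorphisms of
relatively hyperbolic groups. \emph{Groups Geom. Dyn.} 9, 2015.
\bibitem[Hem79]{Hem79} G. Hemion. On the classification of homeomorphisms of
2-manifolds and the classification of 3-manifolds. \emph{Acta Math.} 142, 1979.
\bibitem[Hor17]{Hor17} C. Horbez. The boundary of the outer space of a free
product. \emph{Israel J. Math.} 221, 2017.
\bibitem[Kap96]{Kap96} I. Kapovich. Detecting quasiconvexity: algorithmic
aspects. In \emph{Geometric and computational perspectives on infinite groups},
Amer. Math. Soc., 1996.
\bibitem[KLV01]{KLV01} S. Krsti\'c, M. Lustig and K. Vogtmann. An equivariant
Whitehead algorithm and conjugacy for roots of Dehn twist automorphisms.
\emph{Proc. Edinb. Math. Soc.} 44, 2001.
\bibitem[Los96]{Los96} J. Los. On the conjugacy problem for automorphisms of free
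groups. \emph{Topology} 35, 1996.
\bibitem[Lym20]{Lym20} R. A. Lyman. \emph{Train tracks on graphs of groups and
outer automorphisms of hyperbolic groups.} PhD thesis, Tufts University, 2020.
arXiv:2005.00164.
\bibitem[Lym22]{Lym22} R. A. Lyman. Train track maps on graphs of groups.
\emph{Groups Geom. Dyn.} 16, 2022.
\bibitem[Mar26]{Mar26} A. Martino. The conjugacy problem in cyclic extensions of
one-ended hyperbolic groups. arXiv:2608.08595.
\bibitem[Mos92]{Mos92} B. Moss\'e. Puissances de mots et reconnaissabilit\'e des
points fixes d'une substitution. \emph{Theoret. Comput. Sci.} 99, 1992.
\bibitem[Neu92]{Neu92} W. D. Neumann. The fixed group of an automorphism of a
word hyperbolic group is rational. \emph{Invent. Math.} 110, 1992.
\bibitem[Osi06]{Osi06} D. Osin. Relatively hyperbolic groups: intrinsic geometry,
algebraic properties, and algorithmic problems.
\emph{Mem. Amer. Math. Soc.} 179, 2006.
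\bibitem[Sel95]{Sel95} Z. Sela. The isomorphism problem for hyperbolic groups I.
\emph{Ann. of Math.} 141, 1995.
\end{thebibliography}
\end{document}
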